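# Minimax-Regret Matrix Denoising via Monotonicity of the Oracle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of a symmetric $p\times p$ matrix observed in Gaussian noise, with no assumption on its rank, norm or spectrum. The benchmark is the oracle that keeps the observed eigenvectors and chooses the best eigenvalues with knowledge of the signal. We construct an explicit estimator whose Frobenius risk exceeds that of the oracle by at most $Cp$, for every signal and every dimension, whereas the oracle risk can be of order $p^2$. A matching lower bound shows that the minimax regret has exact order $p$. Consequently, one estimator is within $Cp$ of the Bayes risk for all orthogonally invariant priors. The proof combines a monotonicity property of the oracle with an integral inequality for free convolution.

**Contents.** 1. Introduction. 2. Background on Spectral Functions and Some Notation. 3. Denoising by Eigenvalue Shrinkage. 4. Proofs.

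## 1. Introduction

Matrix denoising is the problem of recovering a matrix from a single noisy copy. When nothing is known about the orientation of the signal, it is natural to retain the eigenvectors or singular vectors of the observation and to correct only its spectrum. The idea goes back to Efron and Morris (1972), and its theory is well developed for signals of low rank (Shabalin and Nobel, 2013; Donoho and Gavish, 2014).

Signals of full rank present a different challenge. Their eigenvalues do not stand apart from those of the noise, and each observed eigenvector mixes many eigenvectors of the signal. The appropriate correction of one eigenvalue then depends on all the others. The usual benchmark, used by Ledoit and Péché (2011) for covariance matrices, is the *oracle* that makes the best correction with knowledge of the signal.

For symmetric matrices in additive noise, Bun, Allez, Bouchaud and Potters (2016) derived a limiting formula for this oracle by the replica method. Lolas and Ying (2021) proved that the formula is asymptotically the best fixed continuous shrinker, when the normalised spectrum of the signal is bounded and converges. Pourkamali, Barbier and Macris (2023) computed the limiting Bayes risk for invariant priors, taking the asymptotic optimality of the formula as an assumption. Semerjian (2024) approached that optimality through polynomial estimators. These results concern the leading order as $p\to\infty$. They leave open the basic finite-sample question: *how closely can an estimator approach the oracle, uniformly over all signals?*

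We answer this question up to an absolute constant. With noise entries of unit variance, the smallest possible worst-case excess risk lies between $2p$ and $Cp$. The upper bound has no logarithmic factor, and allows any configuration of outliers, clusters and spectral gaps. The starting point is a shape constraint: given the observed eigenvalues, the oracle eigenvalues are increasing in mean, and are rarely far out of order. Individual oracle eigenvalues are therefore controlled by local averages, which can be estimated without bias.

## 2. Background on Spectral Functions and Some Notation

Let $\mathcal S_p$ be the space of real symmetric $p\times p$ matrices with the Frobenius norm $\|\cdot\|_F$. We observe
$$Y=X+Z, \tag{1}$$
where $X\in\mathcal S_p$ is unknown and $Z$ belongs to the Gaussian orthogonal ensemble (GOE). That is, the entries $Z_{jl}$, $j\le l$, are independent centred normal variables, of variance $1$ for $j<l$ and $2$ for $j=l$. The eigenvalues of $Y$ are almost surely distinct. We denote them by $\lambda_1<\dots<\lambda_p$, with unit eigenvectors $u_1,\dots,u_p$. The eigenvalues of $X$ are $\theta_1,\dots,\theta_p$.

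For a smooth function $\psi$, write $\psi[x,y]=\{\psi(x)-\psi(y)\}/(x-y)$, with $\psi[x,x]=\psi'(x)$. The derivative of $Y\mapsto\psi(Y)$ is a self-adjoint operator on $\mathcal S_p$ with eigenvalues $\psi[\lambda_j,\lambda_l]$, $j\le l$ (Bhatia, 1997, Section V.3). Twice the divergence of this map is therefore
$$D(\psi)=\sum_{j,l=1}^p\psi[\lambda_j,\lambda_l]+\sum_{j=1}^p\psi'(\lambda_j). \tag{2}$$

For $z=x+\mathrm iy$ in the upper half-plane $\mathbb C_+$, put
$$\hat G(z)=\sum_j\frac1{z-\lambda_j},\qquad \hat V(z)=-\operatorname{Im}\hat G(z)=\sum_j\frac{y}{(\lambda_j-x)^2+y^2}.$$
We will often use the following elementary facts:

- The function $y\mapsto y\hat V(x+\mathrm iy)$ is nondecreasing.
- At most $2y\hat V(z)$ eigenvalues lie in $[x-y,x+y]$.
- We have $|\hat G'(z)|\le\hat V(z)/y$ and $|\hat G''(z)|\le2\hat V(z)/y^2$.

Finally, $\|\cdot\|_r$ denotes the $L^r$ norm of a random variable, and $|\cdot|$ the Euclidean norm of a vector. We write $a\lesssim b$ when $a\le Cb$, and $a\asymp b$ when also $b\lesssim a$. Constants may depend on the order of a moment and on fixed cutoff functions. They never depend on $p$ or $X$.

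## 3. Denoising by Eigenvalue Shrinkage

### 3.1. Oracles and Regret

The risk of an estimator $\tilde X=\tilde X(Y)$ is $\mathcal R(\tilde X,X)=\mathbb E\|\tilde X-X\|_F^2$. Define
$$d_j=u_j^\top Xu_j,\qquad X^{\rm or}=\sum_jd_ju_ju_j^\top,\qquad \mathcal R^{\rm or}(X)=\mathbb E\|X^{\rm or}-X\|_F^2 .$$
For any numbers $a_1,\dots,a_p$,
$$\Big\|\sum_ja_ju_ju_j^\top-X\Big\|_F^2=\|X^{\rm or}-X\|_F^2+\sum_j(a_j-d_j)^2 . \tag{3}$$
Thus $X^{\rm or}$ is, for each realisation of the noise, the best approximation of $X$ that has the eigenvectors of $Y$.

A second benchmark is $\mathcal R^{\rm eq}(X)$, the smallest risk at $X$ of an *equivariant* rule, meaning one that satisfies $\tilde X(OYO^\top)=O\tilde X(Y)O^\top$ for all orthogonal $O$. The value of such a rule commutes with the reflections $\mathrm{Id}-2u_ju_j^\top$, so the rule has the form $\sum_ja_j(\lambda)u_ju_j^\top$. By (3), the best choice of $a_j$ is
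$$m_j=\mathbb E(d_j\mid\lambda),$$
and
$$\mathcal R^{\rm eq}(X)=\mathcal R^{\rm or}(X)+\sum_j\mathbb E\operatorname{Var}(d_j\mid\lambda). \tag{4}$$
Both $d_j$ and $m_j$ depend on the unknown signal. The *regret* of an estimator is its risk minus that of a benchmark. We prove the upper bound against $\mathcal R^{\rm or}$ and the lower bound against $\mathcal R^{\rm eq}$, so each holds for both.

### 3.2. The Shape Constraint and the Estimator

The oracle obeys the following constraint for every signal.

**Lemma 3.1 (Monotonicity of the Oracle).** *Let $j<l$. For every nondecreasing function $g$,*
$$\mathbb E\{g(d_j)\mid\lambda\}\le\mathbb E\{g(d_l)\mid\lambda\}.$$
*In particular, $m_1\le\dots\le m_p$. Moreover,*
$$\mathbb P\{(\lambda_l-\lambda_j)(d_j-d_l)>t\mid\lambda\}\le e^{-t/2},\qquad t>0. \tag{5}$$

Weighted sums of the $d_j$ can be estimated from the data. For a bounded smooth $\psi$ with bounded derivative, the identity of Stein (1981) says that
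$$\delta(\psi):=\operatorname{tr}\{Z\psi(Y)\}-D(\psi)=\sum_j(\lambda_j-d_j)\psi(\lambda_j)-D(\psi) \tag{6}$$
has mean zero. We apply this to functions localised on short intervals.

Fix a smooth function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1/2,1/2]$ and vanishes outside $(-1,1)$. For an interval $I$ with centre $c_I$ and length $h$, set
$$\chi_I(x)=\chi\Big(\frac{x-c_I}h\Big),\qquad\psi_I=\chi_I^2,\qquad N_I=\sum_j\psi_I(\lambda_j).$$
For each integer $k$, we treat the *cell* $[k,k+1)$ in three steps.

1. With $z_k=k+\mathrm i$, compute
$$\hat\kappa_k=\max\{1,\,1-\operatorname{Re}\hat G'(z_k)\}.$$
2. Let $h_k$ be the largest of $1,\frac12,\frac14,\dots$ that does not exceed $\hat\kappa_k^{-2/3}$. Partition the cell into half-open intervals of length $h_k$.
3. For each of these intervals $I$ that contains an eigenvalue, so that $N_I\ge1$, put
$$\varphi_I=\frac1{N_I}\Big\{\sum_j\lambda_j\psi_I(\lambda_j)-D(\psi_I)\Big\}. \tag{7}$$

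Writing $I(j)$ for the interval that contains $\lambda_j$, the estimator is
$$\hat X=\sum_j\varphi_{I(j)}\,u_ju_j^\top . \tag{8}$$

### 3.3. Interpretation and Comparison

By Lemma 3.1, the map $\lambda_j\mapsto m_j$ is monotone. It is therefore the optimal transport map from the observed spectral distribution to that of the best equivariant rule. The estimator approximates this map by a step function. For an eigenvalue at distance more than $3/2$ from all the others, (7) reduces to
$$\varphi_{I(j)}=\lambda_j-2\sum_{l\ne j}\frac1{\lambda_j-\lambda_l},$$
which is the discrete form of the formula of Bun et al. (2016). Where the eigenvalues are dense, (7) averages this singular expression, with a correction for the dependence of the weights on the data.

The choice of $h_k$ has a simple heuristic explanation. Suppose that a cell holds about $W$ eigenvalues, and that the monotone map rises by about $\kappa$ across it. Steps of length $h$ incur a total variance of order $W/h^2$. By monotonicity, their total squared bias is at most of order $Wh\kappa^2$. The choice $h=\kappa^{-2/3}$ balances the two at $W\kappa^{4/3}$. The proof shows that $\hat\kappa_k$ can play the role of $\kappa$, and that even the larger quantities $W\kappa^{3/2}$ sum to $O(p)$. This margin in the exponent is what allows us to avoid logarithmic losses.

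The closest quantitative results concern eigenstate thermalisation. For $\|X\|_{\rm op}\lesssim\sqrt p$, Cipolloni, Erdős, Henheik and Kolupaiev (2023) showed that each $d_j$ in the bulk of the spectrum is, with high probability, within $p^\varepsilon$ of a deterministic value. Cipolloni, Erdős and Henheik (2026) treat general deformations throughout the spectrum. Erdős, Henheik and Riabov (2026) identify the size of the fluctuations at edges and cusps for mean-field models, and find that they are larger near cusps. These results allow non-Gaussian noise and general quadratic forms, and they control individual eigenvectors. In those respects they go beyond ours. Their centring, however, is a function of the unknown signal. Our bound concerns a statistic, is uniform over all of $\mathcal S_p$, and has no factor $p^\varepsilon$.

Several ingredients have precedents in covariance estimation. Stein (1986) combined integration by parts with an ordering of the estimated eigenvalues, and Ledoit and Wolf (2020) smoothed the singular sum with a kernel. The exchange argument behind Lemma 3.1 is of the kind used by Sheena and Takemura (1992). From random matrix theory we use the subordination map of Biane (1997) and the random characteristics of von Soosten and Warzel (2019); see also Huang and Landon (2016).

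### 3.4. Computation

At most $p$ cells contain an eigenvalue, and each $\hat\kappa_k$ takes $O(p)$ operations. A pair $(j,l)$ contributes to $D(\psi_I)$ only if $\psi_I$ is nonzero at $\lambda_j$ or at $\lambda_l$. Each eigenvalue has this property for a bounded number of intervals. Hence the eigenvalues of $\hat X$ are obtained from those of $Y$ in $O(p^2)$ operations.

### 3.5. Oracle Inequality and Minimax Rate

**Theorem 3.2 (Oracle Inequality).** *There is a constant $C$, depending only on $\chi$, such that for every $p\ge1$ and every $X\in\mathcal S_p$,*
$$\mathcal R(\hat X,X)-\mathcal R^{\rm or}(X)=\mathbb E\|\hat X-X^{\rm or}\|_F^2\le Cp .$$

The order of the remainder cannot be improved, even against the weaker benchmark.

**Theorem 3.3 (Minimax Regret).** *For every $p\ge1$, with infima over all estimators,*
$$2p\le\inf_{\tilde X}\sup_{X\in\mathcal S_p}\{\mathcal R(\tilde X,X)-\mathcal R^{\rm eq}(X)\}\le\inf_{\tilde X}\sup_{X\in\mathcal S_p}\{\mathcal R(\tilde X,X)-\mathcal R^{\rm or}(X)\}\le Cp .$$

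**Corollary 3.4.** *(i) For every orthogonally invariant prior on $\mathcal S_p$ with finite second moment, the integrated risk of $\hat X$ exceeds the Bayes risk by at most $Cp$.*

*(ii) For every $X\in\mathcal S_p$, we have $\sum_j\mathbb E\operatorname{Var}(u_j^\top Xu_j\mid\lambda)\le Cp$.*

**Remark 3.5 (A Typical Signal of Full Rank).** The lower bound $2p$ uses widely separated eigenvalues. Against $\mathcal R^{\rm or}$, regret of order $p$ is also unavoidable for signals of the same size as the noise. Let $X$ be an independent GOE matrix. Then $X=Y/2+(X-Z)/2$, and the two terms are independent. The Bayes risk is $p(p+1)/2$, while $\mathbb E\,\mathcal R^{\rm or}(X)=p(p-1)/2$. Every estimator therefore has average regret at least $p$.

**Remark 3.6 (Scaling and Scope).** For noise $\sigma Z$ with $\sigma$ known, rescaling gives the remainder $C\sigma^2p$. In the common normalisation $\sigma^2=1/p$ with loss $p^{-1}\|\cdot\|_F^2$, the minimax regret is of order $1/p$. We do not determine the sharp constant, and we do not treat rectangular matrices or non-Gaussian noise.

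## 4. Proofs

**Proof of Lemma 3.1.** Let $U=(u_1,\dots,u_p)$, with the signs of the columns chosen at random. With respect to the product of Lebesgue and Haar measure, $(\lambda,U)$ has density proportional to
$$\prod_{j<l}(\lambda_l-\lambda_j)\,\exp\Big(-\frac14\sum_j\lambda_j^2+\frac12\sum_j\lambda_jd_j\Big), \tag{9}$$
where $d$ depends only on $U$. Exchanging columns $j$ and $l$ preserves Haar measure and multiplies (9) by
$$q=\exp\{(\lambda_l-\lambda_j)(d_j-d_l)/2\}.$$
Hence $\mathbb E(q\mid\lambda)=1$, and Markov's inequality gives (5). The variable $f=g(d_l)-g(d_j)$ changes sign under the exchange, so $2\mathbb E(f\mid\lambda)=\mathbb E\{f(1-q)\mid\lambda\}$. This is nonnegative because $f(1-q)\ge0$. ∎

The proof of Theorem 3.2 bounds the error in each cell in terms of two deterministic numbers, and then sums over cells. It uses two published theorems.

**Theorem 4.1 (Biane, 1997).** *Let $T(\omega)=\sum_j|\omega-\theta_j|^{-2}$. The map $\omega\mapsto\omega+\sum_j(\omega-\theta_j)^{-1}$ is a conformal bijection from $\{\omega\in\mathbb C_+:T(\omega)<1\}$ onto $\mathbb C_+$.*

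**Theorem 4.2 (Meyer's inequality; Nualart, 2006, Section 1.5).** *Let $\xi$ be a standard Gaussian vector in $\mathbb R^n$, and let $F:\mathbb R^n\to\mathbb R^n$ be a bounded $C^1$ map with bounded derivative. For $1<r<\infty$,*
$$\|\langle\xi,F(\xi)\rangle-\operatorname{div}F(\xi)\|_r\le C_r\big(\big\||F(\xi)|\big\|_r+\big\|\|\nabla F(\xi)\|_{\rm HS}\big\|_r\big),$$
*where $C_r$ does not depend on $n$.*

We also use two standard facts. By Harnack's inequality, a positive harmonic function on $\mathbb C_+$ changes by a factor at most $e^t$ between points at hyperbolic distance $t$. By Gaussian concentration, a function of $Z$ that is $1$-Lipschitz for $\|\cdot\|_F$ deviates from its median by more than $t$ with probability at most $2e^{-t^2/4}$. The map $Z\mapsto\lambda$ is $1$-Lipschitz by the Hoffman–Wielandt inequality.

### 4.1. An Integral Inequality for Free Convolution

Let $\Omega$ be the inverse of the map in Theorem 4.1, and define
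$$G(z)=z-\Omega(z)=\sum_j\frac1{\Omega(z)-\theta_j},\qquad V=-\operatorname{Im}G>0 .$$
These are the deterministic counterparts of $\hat G$ and $\hat V$. To the cell $[k,k+1)$ we attach the numbers
$$W_k=\operatorname{Im}\Omega(z_k)=1+V(z_k),\qquad\kappa_k=\operatorname{Re}\Omega'(z_k)=1-\operatorname{Re}G'(z_k).$$

**Lemma 4.3.** *For $z=x+\mathrm iy$, put $v=\operatorname{Im}\Omega(z)=y+V(z)$. Then $v$ is increasing in $y$, and*
$$\tfrac12<\operatorname{Re}\Omega'(z)\le v/y,\qquad|\Omega'(z)|^2\le(v/y)\operatorname{Re}\Omega'(z). \tag{10}$$
*In particular, $1/2<\kappa_k\le W_k$. Furthermore,*
$$\sum_{k:\,V(z_k)\ge3}W_k\,\kappa_k^{3/2}\lesssim p . \tag{11}$$

**Proof.** We have $V=vT(\Omega)$ and $1/\Omega'=1-\sum_j(\Omega-\theta_j)^{-2}$. Thus $|1/\Omega'-1|\le T(\Omega)<1$, which gives $\partial_yv=\operatorname{Re}\Omega'>1/2$.

Define $R>0$ by $R^{-2}=\sum_j|\Omega-\theta_j|^{-4}$. Since $\operatorname{Re}(\Omega-\theta)^{-2}=|\Omega-\theta|^{-2}-2v^2|\Omega-\theta|^{-4}$,
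$$\frac{\operatorname{Re}\Omega'}{|\Omega'|^2}=\operatorname{Re}\frac1{\Omega'}=\frac yv+\frac{2v^2}{R^2}.$$
This proves (10). It also gives
$$v\,(\operatorname{Re}\Omega')^{1/2}\le R. \tag{12}$$

Now take $z=x+\mathrm i$ with $V(z)\ge1$, and let $\alpha=\operatorname{Re}\Omega(z)$. Then $T(\Omega)=V/(1+V)\ge1/2$. The indices with $|\Omega-\theta_j|\le R/2$ contribute at most $(R^2/4)R^{-2}=1/4$ to $T(\Omega)$. Every other index satisfies $|\alpha+\mathrm iR-\theta_j|^2\le5|\Omega-\theta_j|^2$. Hence $T(\alpha+\mathrm iR)\ge1/20$. As $T$ decreases with height, the segment $\alpha+\mathrm i(0,R]$ lies in
$$\mathcal D=\{\omega\in\mathbb C_+:T(\omega)\ge1/20\}.$$
The map $x\mapsto\alpha$ is increasing, with derivative $\operatorname{Re}\Omega'$. By (12) and a change of variables,
$$\int_{\{x:\,V(x+\mathrm i)\ge1\}}v\,(\operatorname{Re}\Omega')^{3/2}\,dx\le\int R\,d\alpha\le\operatorname{area}(\mathcal D). \tag{13}$$

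To bound the area, let $\alpha+\mathrm iy\in\mathcal D$, and let $\nu(\rho)$ count the $\theta_j$ in $[\alpha-\rho,\alpha+\rho]$. Then
$$\frac1{20}\le T(\alpha+\mathrm iy)\le4\sum_{n\ge0}\frac{\nu(2^ny)}{(2^ny)^2}.$$
So for some $n\ge0$, the radius $\rho=2^ny$ satisfies $\nu(\rho)\ge c\,2^{-n/2}\rho^2$, where $c>0$ is absolute. Let $\mathcal D_n$ be the set of points for which this holds with a given $n$.

The intervals $[\alpha-\rho,\alpha+\rho]$ associated with $\mathcal D_n$ have bounded radii, because $\nu\le p$. Vitali's covering lemma provides a disjoint subfamily, with centres $\alpha_a$ and radii $\rho_a$, such that every interval meets a selected one of at least half its radius. Therefore $\mathcal D_n$ is covered by the rectangles
$$[\alpha_a-3\rho_a,\alpha_a+3\rho_a]\times(0,2^{1-n}\rho_a].$$
Disjointness gives $\sum_a\rho_a^2\lesssim2^{n/2}p$. Hence $\operatorname{area}(\mathcal D_n)\lesssim2^{-n/2}p$, and $\operatorname{area}(\mathcal D)\lesssim p$.

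Finally, $V$ and $\operatorname{Re}\Omega'$ are positive and harmonic. For $x\in[k,k+1)$, their values at $x+\mathrm i$ are within a factor $e<3$ of their values at $z_k$. Thus (13) implies (11). ∎

### 4.2. The Observed Spectrum

We compare $\hat G$ with $G$ by following a random characteristic, as in von Soosten and Warzel (2019). The probability space is enlarged to carry a matrix Brownian motion ending at $Z$.

**Lemma 4.4.** *Fix $z=x+\mathrm iy\in\mathbb C_+$, write $V=V(z)$, and put*
$$\ell=\min\Big\{\frac2y,\ \frac{20}V\Big(1+\frac Vy\Big)^{1/10}\Big\}.$$
*There is a random variable $\zeta\ge0$, with $\|\zeta\|_r\lesssim1$ for every $r$, such that on the event $\{\zeta\ell\le y/4\}$ some point $z^*$ satisfies*
$$|z^*-z|\le\zeta\ell,\qquad|\hat G(z^*)-G(z)|\le2\zeta/y .$$

**Proof.** Let $(B_s)_{0\le s\le1}$ be a symmetric matrix Brownian motion with $B_1=Z$. Solve
$$\frac{d\omega_s}{ds}=g_s,\qquad\omega_0=\Omega(z),\qquad\text{where}\quad g_s=\operatorname{tr}H_s,\quad H_s=(\omega_s-X-B_s)^{-1}.$$
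The height $y_s=\operatorname{Im}\omega_s$ decreases from $y+V$, with $dy_s=-y_s\operatorname{tr}|H_s|^2ds$. We stop at the first time $\tau$ at which $y_s=y/2$ or $s=1$. Note that $g_0=G(z)$.

For a symmetric matrix $A$, we have $dB\,A\,dB=\{(\operatorname{tr}A)\mathrm{Id}+A\}ds$. In Itô's formula for $g_s$, the term $\operatorname{tr}H_s\operatorname{tr}H_s^2\,ds$ is cancelled by the motion of $\omega_s$. What remains is
$$dg_s=\operatorname{tr}(H_s^2\,dB_s)+\operatorname{tr}H_s^3\,ds .$$
The quadratic variation and the drift satisfy
$$2\operatorname{tr}|H_s|^4ds\le d(y_s^{-2}),\qquad|\operatorname{tr}H_s^3|\,ds\le d(y_s^{-1}).$$
The accumulated drift is thus at most $1/y_s$. The real and imaginary parts of the martingale are time-changed Brownian motions, with clocks at most $y_s^{-2}\le4y^{-2}$. For a standard Brownian motion $\beta$, the variable $\sup_{0<t\le1}|\beta_t|/t^{9/20}$ has all moments. By scaling,
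$$\zeta=\sup_{s\le\tau}\,y^{1/10}y_s^{9/10}\,|g_s-g_0|$$
satisfies $\|\zeta\|_r\lesssim1$. Its definition gives $|g_s-g_0|\le2\zeta/y$ for $s\le\tau$.

Suppose that $\zeta\ell\le y/4$. We claim that
$$\int_0^\tau|g_s-g_0|\,ds\le\zeta\ell .$$
This is immediate if $\ell=2/y$. Otherwise $\zeta\le Vy/80$, so that $-dy_s/ds=-\operatorname{Im}g_s\ge V/2$. The integral is then at most
$$\frac{2\zeta}{Vy^{1/10}}\int_0^{y+V}t^{-9/10}dt=\zeta\ell .$$
Consequently $\omega_s$ stays within $\zeta\ell\le y/4$ of $\Omega(z)+sG(z)$, whose imaginary part is at least $y$. It follows that $\tau=1$. Since $\Omega(z)+G(z)=z$, we may take $z^*=\omega_1$. ∎

From here until the proof of Theorem 3.2 we fix $k$, and abbreviate
$$W=W_k,\qquad\kappa=\kappa_k,\qquad\hat\kappa=\hat\kappa_k,\qquad h_*=\kappa^{-2/3}.$$
Constants do not depend on $k$. Since $1/2<\kappa\le W$, we have $h_*<2$ and $Wh_*\ge W^{1/3}\ge1$.

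**Lemma 4.5.** *There is an absolute constant $c_0>0$ such that the following hold for every $r\ge1$.*

*(a) We have $\|\hat V(z_k)\|_r\lesssim W$. For $|x-k|\le1$ and $0<h\le1$, we have $\|h\hat V(x+\mathrm ih)\|_r\lesssim W(h+h_*)$.*

*(b) We have $\|\hat\kappa/\kappa\|_r+\|\kappa/\hat\kappa\|_r\lesssim1$.*

*(c) Let $A$ be the event that each of $[k-20,k-4]$ and $[k+4,k+20]$ contains at least $W/2$ eigenvalues. If $\kappa\le c_0W$, then $\mathbb P(A^c)\lesssim W^{-r}$.*

**Proof.** (a) Apply Lemma 4.4 at $k+\mathrm iy$, where $y$ is an absolute constant so large that $\mathbb P(\zeta\le y^2/8)\ge3/4$. On that event, Harnack's inequality for $\hat V$ and $V$ gives
$$\hat V(z_k)\lesssim\hat V(z^*)\lesssim V(k+\mathrm iy)+1\lesssim W.$$
Now $\hat V(z_k)^{1/2}$ is the Euclidean norm of $(|z_k-\lambda_j|^{-1})_j$, so it is a $1$-Lipschitz function of $Z$. Gaussian concentration yields $\|\hat V(z_k)\|_r\lesssim W$.

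For the second bound, put $W'=1+V(x+\mathrm i)\asymp W$. If $W'<2$, it suffices to use $h\hat V(x+\mathrm ih)\le\hat V(x+\mathrm i)$. Assume that $W'\ge2$, and first let $h\ge W'^{-2/3}$.

Lemma 4.3 gives $V(x+\mathrm ih)\le W'$, while $V(x+\mathrm i)\ge W'/2$. By continuity, some $y\in[h,1]$ satisfies
$$hW'/2\le yV(x+\mathrm iy)\le hW'.$$
At this point $yV\gtrsim W^{1/3}$ and $V/y\lesssim W^{5/3}$, so $\ell/y\lesssim W^{-1/6}$. The event of Lemma 4.4 therefore fails with probability $\lesssim W^{-r'}$ for every $r'$. On the event, Harnack's inequality gives
$$h\hat V(x+\mathrm ih)\le y\hat V(x+\mathrm iy)\lesssim y\hat V(z^*)\lesssim hW+\zeta .$$
Off the event, use $h\hat V(x+\mathrm ih)\le\hat V(x+\mathrm i)$ and Hölder's inequality. As $hW\gtrsim1$, we obtain $\|h\hat V(x+\mathrm ih)\|_r\lesssim hW$. For $h<W'^{-2/3}$, monotonicity in $h$ then gives the bound $\lesssim W^{1/3}\le Wh_*$.

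(b) If $W<2$, the claim follows from $1\le\hat\kappa\le1+\hat V(z_k)$. Assume that $W\ge2$. Let $z-k$ range over a fixed compact subset of $\mathbb C_+$, on which constants may depend. Harnack's inequality and (10) give
$$V(z)\asymp W,\qquad|G'(z)|\lesssim(\kappa W)^{1/2},\qquad\ell\lesssim W^{-9/10}. \tag{14}$$
Let $\Gamma(z)$ be the supremum of $|\hat G'|$ on the disc of radius $y/4$ about $z$. Lemma 4.4, with the exceptional event treated as in (a), gives
$$\|\hat V(z)-V(z)\|_r\lesssim1+W^{-9/10}\|\Gamma(z)\|_{2r}. \tag{15}$$
The Schwarz integral formula recovers the derivative of a holomorphic function from its imaginary part. It yields
$$\sup_{|z'-z|\le y/4}|\hat G'(z')-G'(z')|\lesssim\int_0^{2\pi}\big|(\hat V-V)(z+\tfrac y2e^{\mathrm it})\big|\,dt. \tag{16}$$

We use (15) twice. First, $\Gamma(z)\lesssim\hat V(z_k)$, so $\|\hat V(z)-V(z)\|_r\lesssim W^{1/10}$. This holds on every fixed compact set, and can therefore be inserted in (16). With (14), it gives $\|\Gamma(z)\|_r\lesssim(\kappa W)^{1/2}$. A second use of (15), followed by (16), now gives
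$$\|\hat V(z)-V(z)\|_r\lesssim\kappa^{1/2},\qquad\|\hat\kappa-\kappa\|_r\lesssim\kappa^{1/2}. \tag{17}$$
For the last bound we used $|\hat\kappa-\kappa|\le|\hat G'(z_k)-G'(z_k)|+1/2$.

This controls $\hat\kappa/\kappa$. Since $\hat\kappa\ge1$, considering the cases $\hat\kappa\ge\kappa/2$ and $\hat\kappa<\kappa/2$ shows that $\kappa/\hat\kappa\le2+4(\hat\kappa-\kappa)^2/\kappa$. This proves (b).

(c) The hypothesis forces $W>1/(2c_0)$, so (14) and (17) apply once $c_0\le1/4$. For all real $t$,
$$\frac1{1+t^2}\le\mathbf 1\{|t|\le8\}+\frac2{64+t^2}.$$
Hence $[x-8,x+8]$ contains at least $\hat V(x+\mathrm i)-\frac14\hat V(x+8\mathrm i)$ eigenvalues. For $x=k\pm12$, (14) gives
$$V(x+\mathrm i)-\tfrac14V(x+8\mathrm i)\ge\tfrac34(W-1)-Cc_0^{1/2}W\ge\tfrac35W,$$
provided that $c_0$ is small enough. By (17) and Markov's inequality, $\mathbb P(A^c)\lesssim(\kappa^{1/2}/W)^{2r}\lesssim W^{-r}$. ∎

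### 4.3. The Stochastic Error

**Lemma 4.6.** *Let $r\ge2$.*

*(a) For $\psi(x)=(z_k-x)^{-1}$ and for $\psi(x)=(z_k-x)^{-2}$, we have $\|\delta(\psi)\|_r\lesssim W$.*

*(b) For an interval $I\subseteq[k,k+1)$ of length $h$,*
$$\Big\|\frac{\delta(\psi_I)^2}{1+N_I}\Big\|_r\lesssim\frac{W(h+h_*)}{h^2}.$$

**Proof.** The matrix $Z/\sqrt2$ is a standard Gaussian vector in $\mathcal S_p$. Theorem 4.2 therefore applies to $\operatorname{tr}\{ZF(Y)\}-2\operatorname{div}F(Y)$, and for $F(Y)=\psi(Y)$ this equals $\delta(\psi)$.

(a) In both cases $\sum_j|\psi(\lambda_j)|^2\le\hat V(z_k)$ and $\sum_{j,l}|\psi[\lambda_j,\lambda_l]|^2\le4\hat V(z_k)^2$. Apply Theorem 4.2 to the real and imaginary parts, and use Lemma 4.5(a).

(b) Take $F(Y)=(1+N_I)^{-1/2}\psi_I(Y)$, so that $\|F\|_F\le1$. We have
$$\psi_I[x,x']^2\le2\{\psi_I(x)+\psi_I(x')\}\,\chi_I[x,x']^2 .$$
If $\psi_I(x)\neq0$, then $|\chi_I[x,x']|\lesssim|c_I+\mathrm ih-x'|^{-1}$. Therefore
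$$\sum_{j,l}\psi_I[\lambda_j,\lambda_l]^2\lesssim N_I\,\hat V(c_I+\mathrm ih)/h .$$
The gradient of $N_I$ is $\psi_I'(Y)$, whose squared norm is $\lesssim N_I/h^2$. Differentiating the factor $(1+N_I)^{-1/2}$ thus adds to $\nabla F$ a rank-one operator whose norm and trace are $O(1/h)$. Theorem 4.2 in $L^{2r}$ gives
$$\Big\|\frac{\delta(\psi_I)^2}{1+N_I}\Big\|_r\lesssim\frac{1+\|h\hat V(c_I+\mathrm ih)\|_r}{h^2}.$$
Lemma 4.5(a) and $Wh_*\ge1$ complete the proof. ∎

### 4.4. The Oscillation of the Oracle

Let $J=\{j:\lambda_j\in[k-1,k+2]\}$, and define
$$\Theta^2=\max_{j,l\in J}\mathbb E\{(d_j-m_l)^2\mid\lambda\},$$
with $\Theta=0$ if $J$ is empty. For $j,l\in J$, both $\operatorname{Var}(d_j\mid\lambda)$ and $(m_j-m_l)^2$ are at most $\Theta^2$. For any function $c$ of $\lambda$, the triangle inequality gives
$$\Theta\le2\max_{j\in J}\big[\mathbb E\{(d_j-c)^2\mid\lambda\}\big]^{1/2}. \tag{18}$$

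**Lemma 4.7.** *We have $\|\Theta\|_{16}\lesssim\kappa^{25/24}$.*

**Proof.** In this proof, $\hat V$, $\hat G$ and $\hat G'$ are evaluated at $z_k$ unless an argument is shown. Put
$$x_j=\lambda_j-k,\qquad b=k-2\operatorname{Re}\hat G,\qquad t_j=d_j-b .$$

*Step 1: a bound valid in every cell.* We show that, for even $r\ge4$,
$$\|\Theta\|_r\lesssim W^{1+1/r}. \tag{19}$$
Fix a smooth $\eta:\mathbb R\to[0,1]$ that equals $1$ on $[-1,2]$ and vanishes outside $(-3,3)$. Write $\eta_j=\eta(x_j)$, $a_j=|\eta_jt_j|$ and $f_j=\eta_j^rt_j^{r-1}$.

The density (9) vanishes when two eigenvalues coincide, and $d$ does not depend on $\lambda$ when $U$ is fixed. Integration by parts in $\lambda$ gives
$$\mathbb E\sum_j\Big[f_j\Big(d_j-\lambda_j+2\sum_{l\ne j}\frac1{\lambda_j-\lambda_l}\Big)+2\frac{\partial f_j}{\partial\lambda_j}\Big]=0. \tag{20}$$
All terms are integrable, because $f_j$ and its derivatives are bounded and the density cancels the singularities.

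Call $l$ *near* if $|x_l|<5$. There are at most $26\hat V$ near indices. If $|x_j|<3$ and $l$ is not near, then
$$\Big|\frac1{\lambda_j-\lambda_l}-\operatorname{Re}\frac1{z_k-\lambda_l}\Big|\lesssim\frac1{1+x_l^2}.$$
So, whenever $f_j\ne0$, the factor multiplying $f_j$ in (20) equals
$$t_j+O(1+\hat V)+2\sum_{l\ne j,\ l\text{ near}}\frac1{\lambda_j-\lambda_l}.$$
The last sum contributes $2(f_j-f_l)/(\lambda_j-\lambda_l)$ for each unordered pair of near indices. Label the pair so that $\eta_l\le\eta_j$, and write
$$\frac{f_j-f_l}{\lambda_j-\lambda_l}=\eta_l^r\,\frac{t_j^{r-1}-t_l^{r-1}}{\lambda_j-\lambda_l}+\frac{\eta_j^r-\eta_l^r}{\lambda_j-\lambda_l}\,t_j^{r-1}.$$
Since $b$ is a function of $\lambda$, Lemma 3.1 shows that the first term has nonnegative conditional mean. The second term is $O(a_j^{r-1})$. Also, $|\partial b/\partial\lambda_j|\le2$, so $|\partial f_j/\partial\lambda_j|\lesssim a_j^{r-1}+a_j^{r-2}$. As $f_jt_j=a_j^r$, (20) gives
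$$\mathbb E\sum_ja_j^r\lesssim\mathbb E\Big[(1+\hat V)\sum_{j\text{ near}}(a_j^{r-1}+a_j^{r-2})\Big].$$
By Young's inequality and Lemma 4.5(a), $\mathbb E\sum_ja_j^r\lesssim\mathbb E(1+\hat V)^{r+1}\lesssim W^{r+1}$. Now (19) follows from (18) with $c=b$ and Jensen's inequality.

If $\kappa>c_0W$, then (19) with $r=24$ proves the lemma. Assume from now on that $\kappa\le c_0W$. By (19), Lemma 4.5(c) and Hölder's inequality, $\|\Theta\mathbf 1_{A^c}\|_{16}\lesssim1$. It remains to show that $\|\Theta\mathbf 1_A\|_{16}\lesssim\kappa$.

*Step 2: a weighted sum of differences.* For $\psi_z(x)=(z-x)^{-1}$, we have $D(\psi_z)=\hat G(z)^2-\hat G'(z)$. Thus (6) reads
$$\sum_j\frac{t_j}{z-\lambda_j}=\{z-b-\hat G(z)\}\hat G(z)-p+\varepsilon(z),\qquad\varepsilon(z)=\hat G'(z)-\delta(\psi_z). \tag{21}$$
Write $\varepsilon$ and $\varepsilon'$ for the value and the derivative at $z_k$. By Lemmas 4.5(a) and 4.6(a), $\|\varepsilon\|_r+\|\varepsilon'\|_r\lesssim W$.

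Let $w_j=(1+x_j^2)^{-2}$. If $F(z)=\sum_jc_j/(z-\lambda_j)$ with real $c_j$, then at $z_k$,
$$2\sum_jw_jc_j=\operatorname{Re}F'-\operatorname{Im}F,\qquad2\sum_jw_jx_jc_j=-\operatorname{Im}F'.$$
Apply this to $\hat G$ and to (21), using $z_k-b-2\hat G=\mathrm i(1+2\hat V)$. We obtain
$$\begin{aligned}
2\sum_jw_j&=\hat V+\operatorname{Re}\hat G', &\quad 2\sum_jw_jt_j&=-(1+2\hat V)\operatorname{Im}\hat G'+\operatorname{Re}\varepsilon'-\operatorname{Im}\varepsilon,\\
2\sum_jw_jx_j&=-\operatorname{Im}\hat G', &\quad 2\sum_jw_jx_jt_j&=\hat V-(1+2\hat V)\operatorname{Re}\hat G'-\operatorname{Im}\varepsilon'.
\end{aligned} \tag{22}$$
Consider
$$S_0=\sum_{j<l}w_jw_l(d_l-d_j)(x_l-x_j)=\sum_jw_j\sum_jw_jx_jt_j-\sum_jw_jx_j\sum_jw_jt_j .$$
Substitute (22) and discard the nonpositive term $-\frac14(1+2\hat V)(\operatorname{Im}\hat G')^2$. Since $|\hat G'|\le\hat V$ and $1-\operatorname{Re}\hat G'\le\hat\kappa$, we get
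$$(S_0)_+\lesssim\hat V\{(1+\hat V)\hat\kappa+|\varepsilon|+|\varepsilon'|\}.$$
Next, define
$$S=\sum_{j<l}w_jw_l|d_l-d_j|(x_l-x_j)=S_0+2\sum_{j<l}w_jw_l(d_j-d_l)_+(\lambda_l-\lambda_j).$$
By (5) and Minkowski's inequality, the last sum has conditional $L^r$ norm $\lesssim(\sum_jw_j)^2\le\hat V^2$. Lemma 4.5(a) and (b) therefore give
$$\|S\|_r\lesssim W^2\kappa. \tag{23}$$

*Step 3: comparison with the two sides.* Work on $A$. Let $J_-$ and $J_+$ be the sets of indices with $x_j\in[-20,-4]$ and $x_j\in[4,20]$, and let $d_-$ and $d_+$ be the averages of $d_j$ over these sets. Each set has at least $W/2$ elements, all with $w_j\gtrsim1$. Hence $\sum_jw_j\gtrsim W$, and
$$|d_+-d_-|\lesssim\frac S{W^2},\qquad\sum_{x_j\le0}w_j|d_j-d_+|+\sum_{x_j>0}w_j|d_j-d_-|\lesssim\frac SW .$$
It follows that $d_-$ and $d_+$ are both within $O(S/W^2)$ of $\sum_jw_jd_j/\sum_jw_j$. By (22), this weighted mean is within $O\{(|\varepsilon|+|\varepsilon'|)/W\}$ of
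$$c=b-\frac{(1+2\hat V)\operatorname{Im}\hat G'}{2\sum_jw_j},$$
which is a function of $\lambda$. So, for $j\in J$,
$$|d_j-c|\lesssim(d_j-d_+)_++(d_--d_j)_++\frac S{W^2}+\frac{|\varepsilon|+|\varepsilon'|}W .$$
The eigenvalues indexed by $J_-$ and $J_+$ lie at distance at least $2$ to the left and to the right of $\lambda_j$, respectively. By (5) and convexity, the first two terms have bounded conditional second moments. The last two terms do not depend on $j$. Thus (18), (23) and Jensen's inequality give $\|\Theta\mathbf 1_A\|_{16}\lesssim\kappa$. ∎

### 4.5. Proofs of the Main Results

Define the conditional error in the cell by
$$\mathcal E_k=\mathbb E\Big\{\sum_{j:\,\lambda_j\in[k,k+1)}(\varphi_{I(j)}-d_j)^2\,\Big|\,\lambda\Big\}.$$

**Proposition 4.8.** *We have $\|\mathcal E_k\|_2\lesssim W\kappa^{3/2}$.*

**Proof.** Fix a deterministic $h\in\{1,\frac12,\frac14,\dots\}$, and let $\mathcal E(h)$ be the conditional error when $h$ is used in place of $h_k$. Sums over $I$ run over the $1/h$ intervals of the partition. Unless a weight $\psi_I$ is present, sums over $j$ run over the eigenvalues in the cell. Since $\varphi_I$ is a function of $\lambda$,
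$$\mathcal E(h)=\sum_j(\varphi_{I(j)}-m_j)^2+\sum_j\operatorname{Var}(d_j\mid\lambda). \tag{24}$$
Let $n_I$ be the number of eigenvalues in $I$, and put
$$n^*=\max_In_I,\qquad Q=\sum_I\frac{\mathbb E\{\delta(\psi_I)^2\mid\lambda\}}{1+N_I}.$$

*The first sum in (24).* When $n_I\ge1$, let $\bar d_I=N_I^{-1}\sum_{j=1}^p\psi_I(\lambda_j)d_j$ and $\bar m_I=\mathbb E(\bar d_I\mid\lambda)$. By (6) and (7), $\varphi_I-\bar d_I=\delta(\psi_I)/N_I$. As $N_I\ge n_I\ge1$,
$$\sum_{I:\,n_I\ge1}n_I\{(\varphi_I-\bar m_I)^2+\operatorname{Var}(\bar d_I\mid\lambda)\}\le2Q .$$
The sets $\{\psi_I>0\}$ lie in $[k-1,k+2]$, and those of alternate intervals lie in disjoint open intervals. By monotonicity, the oscillations of $m_j$ over these sets sum to at most $2\Theta$. Each is at most $\Theta$, so $\sum_j(\bar m_{I(j)}-m_j)^2\le2n^*\Theta^2$. Consequently
$$\sum_j(\varphi_{I(j)}-m_j)^2+\sum_j\mathbb E\{(\bar d_{I(j)}-m_j)^2\mid\lambda\}\lesssim Q+n^*\Theta^2. \tag{25}$$

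*The second sum in (24).* Put $K=3n^*$. The first $K$ and the last $K$ eigenvalues in the cell contribute at most $2K\Theta^2$. For any other index $j$, both $\lambda_{j-K}$ and $\lambda_{j+K}$ lie in the cell, and
$$(d_j-m_j)_+\le(d_j-\bar d_{I(j+K)})_++|\bar d_{I(j+K)}-m_{j+K}|+(m_{j+K}-m_j).$$
Three consecutive intervals cannot hold $K+1$ eigenvalues, so at least two intervals separate $I(j)$ from $I(j+K)$. Every eigenvalue entering $\bar d_{I(j+K)}$ therefore exceeds $\lambda_j+h$. By (5) and convexity, the first term has conditional second moment at most $8/h^2$. The second terms are controlled by (25). For the third, monotonicity and telescoping give $\sum_j(m_{j+K}-m_j)^2\le K\Theta^2$.

The negative part of $d_j-m_j$ is treated in the same way, using $j-K$. The cell contains at most $2\hat V(z_k)$ eigenvalues, so altogether
$$\mathcal E(h)\lesssim h^{-2}\hat V(z_k)+Q+n^*\Theta^2. \tag{26}$$

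*Moments.* Lemma 4.6(b) gives $\|Q\|_4\lesssim h^{-3}W(h+h_*)$. Since $n_I\le2h\hat V(c_I+\mathrm ih)$, Lemma 4.5(a) gives
$$\|n^*\|_8\le\Big(\sum_I\mathbb En_I^8\Big)^{1/8}\lesssim h^{-1/8}W(h+h_*).$$
Put $\rho(h)=\max(h/h_*,h_*/h)$. By (26), Hölder's inequality and Lemma 4.7,
$$\|\mathcal E(h)\|_4\lesssim W(h+h_*)\big(h^{-3}+h^{-1/8}\kappa^{25/12}\big)\lesssim W\kappa^{3/2}\rho(h)^3 .$$
The last step uses $h_*^{-2}=\kappa^{4/3}$ and $h_*^{7/8}\kappa^{25/12}=\kappa^{3/2}$.

*The selected length.* We have $h_k\asymp\hat\kappa^{-2/3}$, so Lemma 4.5(b) and Markov's inequality give $\mathbb P(h_k=h)\lesssim\rho(h)^{-16}$. Summing over dyadic $h$,
$$\|\mathcal E_k\|_2\le\sum_h\mathbb P(h_k=h)^{1/4}\,\|\mathcal E(h)\|_4\lesssim W\kappa^{3/2}\sum_h\rho(h)^{-1}\lesssim W\kappa^{3/2}.\qquad∎$$

**Proof of Theorem 3.2.** By (3), the regret equals $\mathbb E\|\hat X-X^{\rm or}\|_F^2=\sum_k\mathbb E\,\mathcal E_k$. The cells with $V(z_k)\ge3$ contribute $O(p)$, by Proposition 4.8 and (11).

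In every other cell, $\kappa_k\le W_k<4$, so $\|\mathcal E_k\|_2\lesssim1$. Moreover, $\mathcal E_k=0$ when the cell is empty. By the Cauchy–Schwarz inequality,
$$\mathbb E\,\mathcal E_k\lesssim\sum_{j=1}^p\mathbb P\{\lambda_j\in[k,k+1)\}^{1/2}.$$
For each $j$, Gaussian concentration of $\lambda_j$ about its median gives $\sum_k\mathbb P\{\lambda_j\in[k,k+1)\}^{1/2}\lesssim1$. These cells therefore also contribute $O(p)$. ∎

**Proof of Theorem 3.3.** The second inequality follows from (4), and the third from Theorem 3.2.

For the first, consider the prior $X=O\operatorname{diag}(\theta)O^\top$. Here $O$ is Haar distributed and, independently, $\theta_j=Lj+\tau\xi_j$, with $\xi$ a standard Gaussian vector. The prior is orthogonally invariant, so the posterior mean is equivariant and has the form $\sum_ja_j(\lambda)u_ju_j^\top$. By (3) and (4), its regret against $\mathcal R^{\rm eq}$, averaged over the prior, is $\mathbb E|a-m|^2$, where $m=\mathbb E(d\mid\lambda,X)$. The posterior mean minimises the average risk, so this quantity is a lower bound for the minimax regret.

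After conjugation by $O$, the vector $\lambda$ is the spectrum of $\operatorname{diag}(\theta)+Z'$, where $Z'$ is a GOE matrix independent of $\theta$. No function of $\lambda$ estimates $\theta$ better than the posterior mean given this entire matrix. Only the diagonal is informative, and its noise has variance $2$. Hence
$$\mathbb E|a-\theta|^2\ge\frac{2p\tau^2}{2+\tau^2}.$$

Now let $L\to\infty$ with $p$, $\tau$, $\xi$ and $Z'$ fixed. The $j$th eigenvector of $\operatorname{diag}(\theta)+Z'$ has $l$th coordinate $O(1/L)$ for $l\ne j$, while $\theta_l-\theta_j=O(L)$. Thus $d_j-\theta_j=O(1/L)$. Also, $|d-\lambda|\le\|Z'\|_F$, and the Hoffman–Wielandt inequality gives $|\lambda-\theta|\le\|Z'\|_F+2\tau|\xi|$. By Jensen's inequality and dominated convergence,
$$\mathbb E|m-\theta|^2\le\mathbb E|d-\theta|^2\to0 .$$
The triangle inequality in $L^2$ shows that the minimax regret is at least $2p\tau^2/(2+\tau^2)$. Letting $\tau\to\infty$ completes the proof. ∎

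**Proof of Corollary 3.4.** (i) The posterior mean under an invariant prior is equivariant, so its risk at each $X$ is at least $\mathcal R^{\rm or}(X)$. Integrate the bound of Theorem 3.2 over the prior.

(ii) The estimator $\hat X$ is equivariant, so $\mathcal R^{\rm eq}(X)\le\mathcal R(\hat X,X)$. Now use (4) and Theorem 3.2. ∎
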